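\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.4cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\kk}{\mathbf k}\newcommand{\xx}{\mathbf x}\newcommand{\pp}{\mathbf p}
\newcommand{\qq}{\mathbf q}\newcommand{\bs}{\mathbf s}
\newcommand{\FF}{\mathcal F}\newcommand{\VV}{\mathcal V}\newcommand{\RR}{\mathcal R}
\newcommand{\R}{\mathbb R}\newcommand{\T}{\mathbb T}\newcommand{\e}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}\newcommand{\tr}{\operatorname{tr}}
\newcommand{\lA}{\lesssim_A}

\begin{document}
\title{The 2D Hubbard model on the honeycomb lattice away from half filling}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the weakly coupled Hubbard model on the honeycomb lattice at any chemical potential $\mu$ inside the band and away from the van Hove points, with bounds that are uniform as $\mu$ crosses the Dirac point. Let $\Pi(\beta,\mu)$ be the free Cooper bubble. For every $\delta>0$ and small $|U|$ we construct the free energy and the correlations in the whole region $\delta\le1+U\Pi\le1/\delta$, and we prove analyticity and Fermi liquid behavior there. At $\mu=0$ there is no condition on the temperature, as in the theorem of Giuliani and Mastropietro. At small doping the attractive model is controlled down to temperatures $|\mu|\exp(-c/|U\mu|)$, for any $c<\sqrt3\,\pi$. This constant is optimal: we show that the Cooper vertex equals $U/(1+U\Pi)+o(U)$.
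\end{abstract}

\section{Introduction}

Electrons on the honeycomb lattice have two bands that touch at two Dirac points. In neutral graphene the Fermi level lies at the touching. A gate voltage moves it, and the two points open into two closed Fermi curves. A weak short range interaction is irrelevant in the first situation. In the second it is marginal, and the scattering of pairs with opposite momenta produces logarithms of the temperature. Their formal summation gives the criterion of Thouless \cite{Th}: the normal state should survive as long as $1+U\Pi>0$, where $\Pi$ is the free pair bubble. For doped Dirac fermions the corresponding mean field theory is in \cite{KS}.

The neutral case was settled by Giuliani and Mastropietro \cite{GM}. They proved that, at half filling and small $U$, the free energy and the correlations are analytic uniformly in the temperature, and that the propagator keeps its Dirac form. Later developments, such as \cite{GMP,GJ}, remain at half filling. For systems with a Fermi curve, Fermi liquid behavior is known when $|U|\log\beta$ is below a small constant. This was proved by Disertori and Rivasseau \cite{DR} in the rotation invariant case, and by Benfatto, Giuliani and Mastropietro \cite{BGM} for the square lattice at densities low enough to exclude four-particle umklapp. Feldman, Kn\"orrer and Trubowitz \cite{FKT} reach zero temperature, using a counterterm, for Fermi curves without inversion symmetry. The doped honeycomb model was treated by Rivasseau and Wang \cite{RW} at van Hove filling, with a counterterm and for small $|U|\log^2\beta$. In these works the Fermi curve has a fixed size, and none of them approaches the pairing threshold.

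In this paper we remove the assumption of half filling from the theorem of \cite{GM}. A single condition, that of Thouless, covers the semimetal, the doped metal and the crossover between them. No counterterm is used, and umklapp processes are included. For attractive interactions we also show that the condition cannot be relaxed.

\section{The Model and the Main Results}

\subsection{The model}

Let $\mathbb B$ be the lattice generated by $\frac12(3,\pm\sqrt3)$, let $\Lambda=\mathbb B/L\mathbb B$, and let $\delta_1=(1,0)$, $\delta_{2,3}=\frac12(-1,\pm\sqrt3)$. The Hamiltonian is
\begin{equation}
H=-\sum_{x\in\Lambda}\sum_{i,\sigma}\big(a^+_{x,\sigma}b^-_{x+\delta_i,\sigma}+b^+_{x+\delta_i,\sigma}a^-_{x,\sigma}\big)
+U\sum_y\big(n_{y\uparrow}-\tfrac12\big)\big(n_{y\downarrow}-\tfrac12\big)-\mu\sum_{y,\sigma}n_{y\sigma},
\end{equation}
where $y$ runs over both sublattices. The model of \cite{GM} is the case $\mu=0$. We collect $a_{x,\sigma}$ and $b_{x+\delta_1,\sigma}$ in a field $\Psi_{x,\rho,\sigma}$, $\rho=1,2$. The specific free energy is $-(\beta L^2)^{-1}\log\operatorname{Tr}e^{-\beta H}$. The Schwinger functions are the Gibbs averages of time-ordered products of the fields $e^{x_0H}\Psi^\pm e^{-x_0H}$, at distinct times.

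We write $\xx=(x_0,x)$ and $\kk=(k_0,k)$, with $k$ in the Brillouin torus $\T$, which carries the normalized measure $dk$. The Fourier transform $\hat S(\kk)$ of the infinite volume two point function is a $2\times2$ matrix, defined at the Matsubara frequencies $k_0\in\frac\pi\beta(2\mathbb Z+1)$.

\subsection{The non interacting case}

For $U=0$ one has $\hat S=(D^0)^{-1}$, with
\begin{equation}
D^0(\kk)=\begin{pmatrix}-ik_0-\mu&-\overline{v(k)}\\-v(k)&-ik_0-\mu\end{pmatrix},\qquad v(k)=\sum_{i=1}^3e^{ik(\delta_i-\delta_1)}.
\end{equation}
The band energies are $e_\pm=\pm|v|-\mu$, and $v$ vanishes at the Dirac points $p_F^\pm=(\frac{2\pi}3,\pm\frac{2\pi}{3\sqrt3})$. The Fermi set $\{|v|=|\mu|\}$ consists of two strictly convex curves if $0<|\mu|<1$, and of one if $1<|\mu|<3$. The values $\mu=\pm1$ are the van Hove points. The Cooper bubble and the density of states are
\begin{equation}
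\Pi(\beta,\mu)=\frac12\sum_\pm\int dk\,\frac{\tanh(\beta e_\pm/2)}{2e_\pm},\qquad \nu(\mu)=\frac12\int dk\,\delta(|v|-|\mu|).
\end{equation}
Uniformly for $\beta\ge1$ and $\mu$ in a compact subset of $(-3,3)\setminus\{\pm1\}$ (see Appendix \ref{appA}),
\begin{equation}\label{Pi}
\Pi(\beta,\mu)=\nu(\mu)\log(1+\beta|\mu|)+O(1),\qquad \nu(\mu)\asymp|\mu|,\qquad \nu(\mu)=\frac{|\mu|}{\sqrt3\,\pi}+O(\mu^2).
\end{equation}

\subsection{The interacting case}

Let $\Gamma_{\rho_1\rho_2;\rho_3\rho_4}(\kk,\kk')$ be the connected four point function for the process $(\kk'\!\uparrow,-\kk'\!\downarrow)\to(\kk\!\uparrow,-\kk\!\downarrow)$, amputated by four full propagators. We normalize it so that, at first order, it equals $U$ when all the $\rho_i$ coincide. The \emph{Cooper vertex} is $\Gamma=\frac12\sum_{\rho,\rho'}\Gamma_{\rho\rho;\rho'\rho'}$.

\begin{theorem}\label{main}
Let $I\subset(-3,3)\setminus\{\pm1\}$ be compact and let $0<\delta<1$. There are $U_0,c,C>0$ such that the following holds whenever $-U_0\le U\le U_0$, $\mu\in I$, $\beta\ge1$ and
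\begin{equation}\label{cond}
\delta\le1+U\,\Pi(\beta,\mu)\le1/\delta .
\end{equation}

(a) The specific free energy and the Schwinger functions converge as $L\to\infty$. The limits are analytic in $(U,\mu)$ near the given point.

(b) There is a matrix function $D=D^0+\Sigma$ on $\R\times\T$, Hermitian at $k_0=0$, with $\|\Sigma\|\le C|U|(|\mu|+|k_0|+|v|)$ and $\|\partial\Sigma\|\le C|U|$, such that
\begin{equation}\label{two}
\hat S(\kk)=D(\kk)^{-1}\big(1+R(\kk)\big),\qquad \|R(\kk)\|\le C|U|\sqrt{d\,(d+|\mu|)} .
\end{equation}
Here $d=|k_0|+\dist(k,\FF)$ and $\FF=\{k:\det D(0,k)=0\}$. If $\mu=0$, then $\FF=\{p_F^\pm\}$. If $\mu\ne0$, then $\FF$ consists of two ($|\mu|<1$) or one ($|\mu|>1$) convex $C^2$ curves, with curvature between $c/|\mu|$ and $C/|\mu|$. In this case, if $n$ is a suitably oriented unit normal at $p\in\FF$ and $|k_0|+|t|\le c|\mu|$,
\begin{equation}\label{qp}
\hat S(k_0,p+tn)=\frac1{Z(p)}\,\frac{P(p)+O\big(\sqrt{d/|\mu|}\big)}{-ik_0+v_F(p)\,t}.
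\end{equation}
The matrix $P(p)$ is a rank one projection, and $Z(p)=1+O(U)$ and $v_F(p)=|\nabla|v|(p)|+O(U)$ are real.

(c) Let $\mu\neq0$, $k,k'\in\FF$ and $|k_0|=|k_0'|=\pi/\beta$. Then $|\Gamma(\kk,\kk')|\le C|U|$, and
\begin{equation}\label{cooper}
\Gamma(\kk,\kk')=\frac{U}{1+U\,\Pi(\beta,\mu)}+o(U)\qquad\text{as }U\to0 .
\end{equation}
The error is uniform in $\beta$ and $\mu$, and in $k,k'$ as long as the tangents at $k$ and $k'$ stay away from being parallel.
\end{theorem}

\noindent{\bf Remarks.}

1) If $\mu=0$, or more generally if $\beta|\mu|$ is bounded, (\ref{cond}) holds for all small $U$. This regime contains the one of \cite{GM}. It needs only Section \ref{dirac}, whose estimates also hold for complex $U$.

2) Let $U<0$. By (\ref{Pi}), condition (\ref{cond}) reads $\log(1+\beta|\mu|)\le(1-\delta+O(U))/(|U|\nu(\mu))$. At small doping the exponent is $\sqrt3\pi/|U\mu|$, up to a factor close to one. For $U>0$ any fixed multiple of this exponent is allowed. Thus the accessible temperature tends to zero exponentially fast as $\mu\to0$ at fixed $U$.

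3) By (\ref{cooper}), the ratio $\Gamma/U$ takes arbitrarily large values in the region $1+U\Pi>0$, however small $U_0$ is. Hence the theorem is false for $\delta=0$, and the Thouless line is the exact boundary of the weakly coupled Fermi liquid for $U<0$. We make no claim about what happens beyond this line.

4) Two cases remain open here. The van Hove points and the band edges are excluded. For $U>0$ one expects the Fermi liquid to persist down to the much lower Kohn--Luttinger scale \cite{KL}, which we do not reach.

\medskip
Several tools come from earlier work. The treatment of the scales above $|\mu|$ follows \cite{GM}. Sectors were introduced in \cite{FMRT}; see \cite{W} for counting on convex curves. The gain obtained by fixing several sectors, and the use of a moving Fermi curve, are ideas of \cite{FKT,BGM}. The Wick ordered flow equation is that of \cite{S}. The better behavior of tangential derivatives and the dominance of the Cooper ladder are known in perturbation theory from \cite{FST} and \cite{FT}. What we add is the matching of the Dirac and Fermi regimes uniformly in $\mu$, the treatment of umklapp, and a non-perturbative control of the ladder and of the curvature when $U\Pi$ is of order one.

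Section \ref{grass} sets up the expansion. Section \ref{dirac} integrates the scales above $|\mu|$, and Section \ref{fermi} those below. Section \ref{schw} completes the proof of Theorem \ref{main}. The geometric estimates are in the appendices.

\section{Renormalization Group Analysis}

Two large constants $\gamma$ and $z$ are fixed below, $z$ after $\gamma$. The constants in $\lesssim$ depend only on $I,\gamma,z$. We write $C_0$ for constants that depend only on $I$. The symbol $o(1)$ denotes a quantity that vanishes as $U\to0$, uniformly in $\beta,\mu$ and in the scale. We fix a smooth cutoff $0\le\chi\le1$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

\subsection{Grassmann integration}\label{grass}

We use the Grassmann representation of \cite[Sec.~III.A]{GM}, which is not affected by $\mu$. The propagator is $(D^0)^{-1}$, defined at equal times as the average of its one-sided limits. The interaction is $V_U$, where for a scalar or a $2\times2$ matrix $\lambda$
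\[
V_\lambda(\psi)=\sum_{\rho,\rho'}\lambda_{\rho\rho'}\int d\xx\ \psi^+_{\xx\rho\uparrow}\psi^+_{\xx\rho\downarrow}\psi^-_{\xx\rho'\downarrow}\psi^-_{\xx\rho'\uparrow}.
\]
The representation is an identity of power series in $U$. After the ultraviolet integration of Section \ref{dirac}, the integral at finite $L$ is finite dimensional. Both sides are then analytic for $|U|<U_0$, so the identity holds there.

\emph{Kernels.} It is convenient to keep all kernels on $\R\times\mathbb B$, so that their Fourier transforms are defined for all real $k_0$. An \emph{interaction} is a series
\[
V=\sum_{n=2,4,\dots}\int V_n(\xi_1,\dots,\xi_n)\,\psi_{\xi_1}\cdots\psi_{\xi_n},\qquad \xi=(\xx,\rho,\sigma,\pm),
\]
whose kernels are antisymmetric, translation invariant measures. It acts on fields on the space-time torus by extending them (anti)periodically and restricting one point to a fundamental domain. Constant terms contribute to the free energy and are set aside. We let $|V_n|_{\e,p}$ be the total mass of $(1+\e\operatorname{diam}\{\xx_1,\dots,\xx_n\})^p|V_n|$, with one point fixed and all indices summed. Covariances and quadratic kernels are identified with their Fourier transforms.

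For a covariance $C$, let $C^\sharp$ be its (anti)periodization. It is given by the Fourier integral $\int^\sharp$ in which $k_0$ is summed over the Matsubara frequencies. At finite $L$ also $k$ is summed; until Section \ref{schw} we take $L=\infty$. We call $g$ a \emph{determinant bound} for $C$ if
\[
\big|\det\big(\langle e_a,e'_b\rangle\,C^\sharp(\xi_a,\xi_b')\big)_{a,b\le n}\big|\le g^{2n}
\]
for all points and all vectors $e_a,e_b'$ of norm at most one. By Gram's inequality one can take $g^2\le C_0\int^\sharp\|C\|$. By Laplace's expansion, determinant bounds add when covariances are added.

Let $e^{\Delta_C}$ be the Gaussian convolution with covariance $C^\sharp$. Given several copies $\psi_a$ of the field, $\Delta_C^{a}$ acts on the copy $a$, and $\Delta_C^{ab}$ contracts a field of $a$ with one of $b$ by $C^\sharp$ (a \emph{loop line}). The operator $T_C^{ab}$ does the same with $C$ in place of $C^\sharp$ (a \emph{tree line}). For $0\le t\le1$ set
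\begin{equation}\label{tree}
\RR_t^C(V)=-\sum_{r\ge1}\frac1{r!}\sum_{\mathcal T}\int_{[0,t]^{\mathcal T}}\prod_{ab\in\mathcal T}dt_{ab}\,T_C^{ab}\
e^{\,t\sum_a\Delta^a_C+\sum_{a<b}(t-t_{ab})\Delta_C^{ab}}\prod_{a=1}^r\big(-V(\psi_a)\big)\Big|_{\psi_a=\psi}.
\end{equation}
Here $\mathcal T$ is a tree on $\{1,\dots,r\}$, and for $ab\notin\mathcal T$ the number $t_{ab}$ is the maximum of the parameters along the path from $a$ to $b$. On the torus the tree lines periodize to $C^\sharp$, and (\ref{tree}) becomes the Brydges--Kennedy formula for $-\log e^{t\Delta_C}e^{-V}$ \cite{BK,SW}. Differentiating in $t$, either the exponent is differentiated or one $t_{ab}$ reaches $t$ and the tree splits in two. Hence $V_t=\RR_t^C(V)$ satisfies
\begin{equation}\label{pol}
\dot V_t=\Delta_CV_t-\tfrac12T_C^{12}\,V_t\otimes V_t .
\end{equation}

\begin{lemma}\label{Ltree}
Let $|V|_y=\sum_ny^n|V_n|_{\e,p}$. If $C$ has determinant bound $g$, then $|e^{\pm\Delta_C}V|_y\le|V|_{y+g}$, and the term of order $r$ in (\ref{tree}) has norm $|\cdot|_y$ at most $(C_0|C|_{\e,p}/g^2)^{r-1}|V|^r_{y+3g}$.
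\end{lemma}

\begin{proof}
The matrix $(t-t_{ab})$, with $t_{aa}=0$, is positive semidefinite \cite{SW}. So each field contracted by a loop line costs $g$, and each external field costs $y$. This gives the first bound. The weight is submultiplicative along the tree, so each tree line costs $C_0|C|_{\e,p}$. There are $(r-2)!/\prod_a(d_a-1)!$ trees with degrees $d_a$, and $\sum_a d_a=2(r-1)$. After extracting $g^{-2(r-1)}$, a vertex with $n$ legs thus contributes $|V_n|_{\e,p}\sum_dd\binom nd(y+g)^{n-d}g^d\le|V_n|_{\e,p}(y+3g)^n$.
\end{proof}

We also need an elementary estimate. If $b$ is a smooth bump of radius $\e\le\e'$ centered at $\bar\kk$, and $p\ge1$, then
\begin{equation}\label{bump}
|(w-w(\bar\kk))\,b|_{\e,p}\lesssim(\e/\e')\,|w|_{\e',p}.
\end{equation}
Indeed, take $\bar\kk=0$ and work in position space. The difference between $b$ and its translate by $\mathbf y$ has norm $\lesssim\e|\mathbf y|(1+\e|\mathbf y|)^{p-1}$.

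\emph{Dressing the propagator.} A quadratic term supported where $C=0$ passes unchanged through $\RR^C$; we call it \emph{inert}. We shall construct alternately covariances and quadratic kernels $K$, each $K$ being supported where all the previous covariances vanish. Let $\Sigma$ be the sum of all the $K$ and $D=D^0+\Sigma$. The covariances will add up to $D^{-1}$ at the Matsubara frequencies. The model is equivalent to the one with propagator $D^{-1}$ and interaction $V_U-\Sigma$, and by inertness each $K$ need only be subtracted when it is constructed. If $\VV$ is the final effective interaction, then
\begin{equation}\label{SV}
\hat S=D^{-1}-D^{-1}\VV_2D^{-1},
\end{equation}
and the higher connected functions are the kernels of $\VV$ with $D^{-1}$ attached to each leg.

\begin{lemma}\label{Lsym}
The quadratic kernels $w$ generated with cutoffs that are even in $k_0$ and in $k$ satisfy:

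(i) $w(-\kk)=\overline{w(\kk)}$ for real $U,\mu$, and $w(k_0,-k)^T=w(k_0,k)$.

If the cutoffs depend only on $k_0^2+|v|^2$, they also satisfy:

(ii) $w(0,p_F^\pm)$ is diagonal, and $\det(D^0+w)$ is invariant under rotations by $2\pi/3$;

(iii) $\sigma_3w(-k_0,k;-\mu)\sigma_3=-w(k_0,k;\mu)$.
\end{lemma}

\begin{proof}
The transformations (1)--(7) of \cite[Lemma 1]{GM} leave $V_U$ and the $\mu$-term invariant, and (8) there maps $\mu$ to $-\mu$. The formula (\ref{tree}) is covariant under all of them. Item (i) follows from (5) and (7), and (iii) from (8). The rotation (4) conjugates $w$ by a diagonal unitary matrix which is not scalar at $p_F^\pm$; this gives (ii).
\end{proof}

By the same transformation as in (iii), it is enough to prove Theorem \ref{main} for $\mu\ge0$.

\subsection{Free energy: The ultraviolet integration and the Dirac regime}\label{dirac}

Let $\omega=(k_0^2+|v|^2)^{1/2}$ and $\omega_h=100\gamma^{-h}$. Let $h^*$ be the last $h\ge0$ with $\omega_h\ge16\max\{\mu,1/\beta\}$. Put $\chi_{[h]}=\chi(\omega/\omega_h)$ and $\zeta_{[h]}=\chi(2\omega/\omega_h)$.

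The integration number $0$ uses the covariance $(1-\chi_{[0]})(D^0)^{-1}$. Let $w_{[h]}$ and $X_{[h]}$ be the changes of the quadratic and quartic kernels in the integration number $h$. After it we move $\zeta_{[h]}w_{[h]}$ to the propagator, and set
\[
D_{[h]}=D^0+\sum_{i\le h}\zeta_{[i]}w_{[i]} .
\]
The integration number $h+1\le h^*$ uses $(\chi_{[h]}-\chi_{[h+1]})D_{[h]}^{-1}$. The remainder $(1-\zeta_{[h]})w_{[h]}$ is a vertex in that integration and is inert afterwards.

\begin{lemma}\label{Ldirac}
Let $V_{[h]}$ be the interaction after the integration number $h\le h^*$. In the norm $|\cdot|_{\omega_h,10}$,
\begin{equation}\label{dir1}
|w_{[h]}|\lesssim|U|\omega_h^2,\qquad|X_{[h]}|\lesssim U^2\omega_h,\qquad b_h:=\sum_{n\ge6}z^n\omega_h^{n-3}|V_{[h],n}|\lesssim U^2\omega_h^2 .
\end{equation}
Moreover $\|w_{[h]}(0,p_F^\pm)\|\lesssim|U|\omega_h|\mu|$, and $\int|\xx|^2|w_{[h]}(\xx)|\lesssim U^2\omega_h$ for $h\ge1$.
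\end{lemma}

\begin{proof}
We prove (\ref{dir1}) by induction for all complex $\mu$ with $|\mu|<\omega_h/16$; the kernels are analytic in this disc. By Lemma \ref{Lsym}(ii) and (iii), $w_{[h]}(0,p_F^\pm)$ vanishes at $\mu=0$. So its stated bound follows from (\ref{dir1}) and the Schwarz lemma.

The first covariance decays faster than any power, and it differs from $(-ik_0+1)^{-1}$ by $O((1+k_0^2)^{-1})$. By \cite{PS}, the time-ordered propagator with symbol $(-ik_0+1)^{-1}$ has determinant bound $2$, for all $\beta$ and $L$. Our convention at equal times adds a multiple of a Kronecker delta, which is a Gram matrix. Hence $g\lesssim1$, and Lemma \ref{Ltree} gives (\ref{dir1}) for $h=0$.

Assume the bounds up to $h$, and let $|\mu|<\omega_{h+1}/16$. Multiply $D_{[h]}-D^0$ by a bump equal to one on the support of $\chi_{[h]}$. By (\ref{bump}) at the two Dirac points, the product has norm $\lesssim\sum_{i\le h}|U|\omega_i(\omega_h+|\mu|)\lesssim|U|\omega_h$. The norm $|\cdot|_{\omega_h,10}$ is an algebra norm, and $\|(D^0)^{-1}\|\lesssim1/\omega$ for $\omega\ge\omega_{h+1}/2$. A Neumann series then shows that the next covariance has norm $\lesssim\omega_h^{-1}$ and $g\lesssim\omega_h$, with constants independent of $z$.

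Take $z$ large, and apply Lemma \ref{Ltree} with $y=z\omega_h/2$. The quartic kernel is $V_U+\sum_{i\le h}X_{[i]}$. In the normalization of $b_h$, it and the quadratic vertex have size $\lesssim|U|\omega_h$. Therefore
\begin{gather*}
\omega_h^{-1}|w_{[h+1]}|\lesssim|U|\omega_h+b_h,\qquad\omega_h|X_{[h+1]}|\lesssim b_h+U^2\omega_h^2,\\
b_{h+1}\le\sup_{n\ge6}2^n\gamma^{3-n}\,b_h+O(U^2\omega_h^2).
\end{gather*}
For $\gamma\ge128$ the supremum is at most $\gamma^{-2}/2$, and the induction closes for small $U$.

Finally, $w_{[h+1]}$ is the tadpole of the quartic kernel plus a term of norm $O(U^2\omega_h^3)$. Since $V_U$ is local, the second moment of the tadpole is $\lesssim\omega_h^2\sum_{i\le h}U^2\omega_i^{-1}\lesssim U^2\omega_h$.
\end{proof}

Consequently $\Sigma_*=D_{[h^*]}-D^0$ satisfies $\|\Sigma_*\|\lesssim|U|(\mu+\omega)$ and $\|\partial\Sigma_*\|\lesssim|U|$. In the region $\omega\le\omega_{h^*}/2$, which contains the Fermi set, all the $\zeta_{[h]}$ equal one. There
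\begin{equation}\label{dir2}
\|\partial^\alpha\Sigma_*\|\lesssim|U|\,\omega_{h^*}^{2-|\alpha|},\qquad2\le|\alpha|\le10 .
\end{equation}
For $|\alpha|>2$ this holds everywhere.

If $\beta\mu\le\pi\gamma$, then $\omega_{h^*}\asymp1/\beta$, and we finish with one more integration. Its covariance is $\chi_{[h^*]}\big(1-\chi(2\beta|k_0|/\pi)\big)D_{[h^*]}^{-1}$. It agrees with $\chi_{[h^*]}D_{[h^*]}^{-1}$ at the Matsubara frequencies and obeys the same bounds as the previous ones.

\subsection{Free energy: The Fermi regime}\label{fermi}

Now let $\beta\mu>\pi\gamma$, so that $\omega_{h^*}\asymp\mu$. We measure momenta, energies and fields in units of $\mu$, and space-time in units of $1/\mu$. Then $U,\beta,\nu$ become
\[
u=\mu U,\qquad\bar\beta=\mu\beta,\qquad\bar\nu=\nu/\mu\asymp1 .
\]
The Fermi curves have size of order one, uniformly as $\mu\to0$. Let $\e_j=\gamma^{-j}$, $l_j=\e_j^{1/2}$ and $N_j=1/l_j$. Let $J$ be the last $j$ with $\e_j\ge\pi/\bar\beta$. By (\ref{Pi}) and (\ref{cond}),
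\begin{equation}\label{uJ}
\delta/2\le1+u\bar\nu j\log\gamma\le2/\delta\quad(0\le j\le J),\qquad J|u|\lesssim1/\delta .
\end{equation}

\emph{Multiscale analysis.} Put $D_0=D_{[h^*]}$. Given $D_j$, define
\[
E_j=\det D_j,\qquad\FF_j=\{k:E_j(0,k)=0\},\qquad\chi_{j+1}=\chi(|E_j|/\e_{j+1}).
\]
By Lemma \ref{Lsym}(i), $E_j(0,\cdot)$ is real and $\FF_j=-\FF_j$.

We first integrate $(\chi_{[h^*]}-\chi_1)D_0^{-1}$, whose norm and determinant bound are $O(1)$. We apply $e^{\Delta}$ with covariance $\chi_1D_0^{-1}$ to the result, and call $W_0'$ what we obtain, without the inert terms. By Lemmas \ref{Ltree} and \ref{Ldirac}, in the norm $|\cdot|_{1,4}$ with radius $y=2z$,
\begin{equation}\label{init}
W'_{0,2}=O(u),\qquad W'_{0,4}=V_u+O(|Uu|),\qquad W'_{0,\ge6}=O(u^2).
\end{equation}

We write $w$ for the quadratic kernel of $W$, with the same labels. Let $\phi_j$ be a real mollifier in $\kk$ of radius $\e_j$, even in $k_0$ and in $k$, with vanishing moments of orders one to three. For $j=1,\dots,J$ we first dress the propagator:
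\begin{equation}\label{absorb}
\begin{gathered}
K_j=\chi(2|E_{j-1}|/\e_j)\,(\phi_j*w'_{j-1}),\qquad D_j=D_{j-1}+K_j,\qquad B_j=\chi_jD_j^{-1},\\
W_j=\exp\big(\Delta_{B_j-\chi_jD_{j-1}^{-1}}\big)W'_{j-1}-K_j .
\end{gathered}
\end{equation}
Then we integrate $C_j=(\chi_j-\chi_{j+1})D_j^{-1}$:
\begin{equation}
W_j^t=e^{\Delta_{B_j-tC_j}}\,\RR_t^{C_j}\big(e^{-\Delta_{B_j}}W_j\big),\qquad W_j'=W_j^1 .
\end{equation}
Thus $W_j$ is the effective interaction, Wick ordered with respect to the covariance $B_j$ that remains to be integrated. The singular function $B_j$ enters only through $B_j^\sharp$. The mollifier prevents a loss of derivatives along the flow. In the last step we replace $\chi_{J+1}$ by $\chi_J\chi(2\bar\beta|k_0|/\pi)$, which vanishes at all Matsubara frequencies. So $W_J'$ is $\VV$, up to the inert terms of Section \ref{dirac}.

\emph{Sectors and norms.} We shall prove inductively, with a large constant $A=A(I,\delta)$, that
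\begin{equation}\label{H}
\|\partial^\alpha K_j\|\lA|u|\e_j^{2-|\alpha|}\quad(|\alpha|\le7),\qquad\text{the curvature of $\FF_j$ lies in }[C_0^{-1},C_0].
\end{equation}
The constant in $\lA$ may depend on $A$ and $\delta$. Assume (\ref{H}) up to scale $j$. For small $U$, the following facts hold with constants independent of $A$.

Near the curves, $E_j$ is $o(1)$-close in $C^1$ to the free determinant, and $|E_j|\asymp d_j:=|k_0|+\dist(k,\FF_j)$. The curves $\FF_{j-1}$ and $\FF_j$ are $o(\e_j)$-close. Also $\|\partial^\alpha D_j\|\lesssim\e_j^{3/2-|\alpha|}$ for $2\le|\alpha|\le7$. Let $\Omega_j=\{d_j<C_0\e_j\}$ contain the support of $\chi_j$, and let $O_j=\{d_j<\e_j/C_0\}$ be a region where the cutoff in $K_j$ equals one.

Cover $\Omega_j$ by $O(N_j)$ boxes of size $C_0\e_j\times C_0\e_j\times l_j$, centered on $\FF_j$ at spacing $\asymp l_j$, with long side along the tangent $\tau$. We choose the family symmetric under $\kk\to-\kk$. The doubled boxes are the \emph{sectors}; each meets at most $C_0$ others. Let $\theta_s$ be smooth functions, adapted to and supported in the sectors $s$, with $\sum_s\theta_s=1$ on $\Omega_j$. We take $\gamma$ so large that the $\e_{j+1}$-neighborhood of the sectors of scale $j+1$ lies in $O_j$.

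Drop the index $j$ for a moment. Suppose $f$ is supported in a bounded dilate of a sector, and $|(l\partial_\tau)^a(\e\partial)^\alpha f|\le1$ for $a\le1$, $|\alpha|\le6$. Then $|f|_{\e,4}\le C_0$, by Plancherel and Cauchy--Schwarz with the weight $(1+l|x_\tau|)(1+\e|\xx|)^6$. On a sector, $|\partial_\tau E|\lesssim l$: this holds on the curve by the curvature bound, and $\e\|\partial^2E\|\lesssim l$. So the criterion applies to $\e C_j$ localized to a sector. We conclude that $|\theta_s|_{\e,4}\le C_0$ and that, in each sector,
\begin{equation}\label{cov}
|C_j|_{\e,4}\lesssim\e^{-1},\qquad g^2\lesssim l\cdot\frac1{\bar\beta}\sum_{|k_0|\lesssim\e}\int_{|r|\lesssim\e}\frac{dr}{|k_0|+|r|}\lesssim\e^{3/2},
\end{equation}
where $g$ is a Gram bound for $B_j-tC_j$ and for $C_j$.

We orient the momenta of the legs so that they add up to zero. A \emph{decomposition} of $W_n$ is a family $W_n^{\bs}$, indexed by $n$-tuples of sectors, with Fourier transforms supported in these sectors and adding up to $\hat W_n$ on $\Omega_j^n$. The \emph{standard} one is obtained by multiplying each leg by $\theta_s$. For $F=1,3,5$, let $|W_n|_F$ be the sum of $|W_n^\bs|_{\e,4}$ over the sectors of $n-F$ legs, maximized over the other $F$ legs and their sectors. Define
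\begin{equation}
\|W\|_F=N^{(F-1)/2}\sum_{n>F}y^n\,\e^{3n/4-5/2}\,|W_n|_F,\qquad\|W\|=\|W\|_1+\|W\|_3+\|W\|_5 .
\end{equation}
For $W_j$ we use the standard decomposition and the radius $y=4z$. For $W_j^t$ we use $y=2z$, and for increments $y=z$. Since a momentum lies in at most $C_0$ sectors, on $\Omega_j$ and for $|\alpha|\le4$ we have
\begin{equation}\label{sup}
\e^{|\alpha|}|\partial^\alpha\hat W_2|\lesssim\e\|W_2\|_1,\qquad\e^{|\alpha|}|\partial^\alpha\hat W_4|\lesssim\|W_4\|_3,\qquad\e^{|\alpha|}|\partial^\alpha\hat W_6|\lesssim\e^{-1}\|W_6\|_5 .
\end{equation}

\begin{lemma}\label{Lstep}
If $\|W_j\|$ is small, then $W=W_j^t$ has a decomposition with $\|W-W_j\|\lesssim\|W_j\|^2$, and
\begin{equation}\label{wick}
\dot W=-\tfrac12\,T^{12}_{C_j}\exp\big(\Delta^{12}_{B_j-tC_j}\big)\,W\otimes W=\sum_{m\ge1}Q^m .
\end{equation}
Here $Q^m$ is the term in which $m$ lines join the two vertices. The tails of the sum satisfy
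\begin{equation}\label{gain}
\|Q^{\ge3}\|_1\lesssim\frac{\|W\|_1\|W\|_3}N,\qquad\|Q^{\ge5}\|_1\lesssim\frac{\|W\|_1\|W\|_5}{N^2},\qquad\|Q_4^{\ge3}\|_3\lesssim\|W\|_1\|W_{\ge6}\|_3 .
\end{equation}
\end{lemma}

\begin{proof}
Treat the sector as one more index of the field. Each covariance is then multiplied by bumps equal to one on the sectors of its two ends. It obeys (\ref{cov}), and it vanishes unless these sectors are neighbors up to the sign. We repeat the proof of Lemma \ref{Ltree}; only the sum over sectors needs a comment.

Fix the sectors of $F$ external legs. Each tree line splits these legs into an odd and an even set; orient it from the odd side to the even side. Count the fixed legs as incoming. Then every vertex $a$ has an odd number $F_a\le F$ of incoming lines, and $\sum_a(F_a-1)=F-1$. Sum over the sectors starting from the sinks. Each vertex is bounded by its norm $|\cdot|_{F_a}$, and the powers of $N$ match. For $z$ large compared with the constant in (\ref{cov}), the first claim follows, since the linear term of $W_j^t$ is exactly $W_j$. Equation (\ref{wick}) follows from (\ref{pol}).

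By Taylor's formula, $Q^{\ge m}$ is an integral of terms with $m$ explicit lines and a factor $\exp(t'\Delta^{12})$, $0\le t'\le1$. This factor is estimated by the Gram bound. The polynomial factors in the numbers of legs are absorbed by passing from radius $2z$ to $z$. Orient the explicit lines away from the vertex that carries the fixed leg. The other vertex has $m$ fixed sectors, which gives the first two bounds.

In $Q_4^{\ge3}$ one vertex has at least six legs. If the other vertex carries a fixed leg, orient the explicit lines towards the large vertex. Otherwise the large vertex carries all three fixed legs, and we orient the lines away from it.
\end{proof}

\begin{lemma}\label{Lscale}
Let $Y$ be an interaction without quadratic part, decomposed at scale $i<j$, and let $R=N_j/N_i$. Pass to the standard decomposition at scale $j$, and from radius $z$ to $4z$. Up to a constant, the term $(n,F)$ of the norm is multiplied by at most $R$ for $(4,1)$, by $1$ for $(4,3)$ and $(6,1)$, and by $R^{-1}$ in all the other cases.
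\end{lemma}

\begin{proof}
A sector of scale $j$ meets at most $C_0$ sectors of scale $i$, and one of scale $i$ meets at most $C_0R$ of scale $j$. Momentum conservation determines the last sector up to $C_0n$ choices. So $|Y_n|_F$ grows by at most $C_0^nR^{n-F-1}$. With the normalization the factor is $(4C_0)^nR^{(7-F-n)/2}$. Choose $\gamma^{1/4}\ge4C_0$.
\end{proof}

The lemma also applies to (\ref{init}), regarded as a decomposition with one sector and $N_0=1$.

\begin{theorem}\label{flow}
There is $A=A(I,\delta)$ such that, for $U$ small and $1\le j\le J$, (\ref{H}) holds and $\|W_j\|\le A|u|$.
\end{theorem}

\begin{proof}
We proceed by induction on $j$, using the statements on the previous scales. The constant $A$ is fixed in Step 5, and $U$ is taken small last.

\smallskip
\emph{Step 1: the increments.} The difference $D_{j+1}^{-1}-D_j^{-1}$ is bounded by a constant times $\|K_{j+1}\|/|E_jE_{j+1}|$, and also by a constant times $|E_j|^{-1}+|E_{j+1}|^{-1}$. Take the geometric mean. The covariance by which the Wick ordering changes in (\ref{absorb}) then has, in each sector,
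\[
g^2\lesssim\e_j^{3/2}\eta_j,\qquad\eta_j=\big(\sup\|K_{j+1}\|/\e_j\big)^{1/2}\lA(|u|\e_j)^{1/2}.
\]
The bound on $K_{j+1}$ used here comes from Step 2, and depends only on the integration at scale $j$. Each contraction with this covariance brings a factor $\eta_j$. So the change of ordering modifies the kernels with $n\ge4$ by $\lesssim\eta_j\|W'_{j,\ge6}\|$.

Let $Y_i$ be the part with $n\ge4$ of $W_{i+1}-W_i$. Sum these increments, moving each directly to scale $j$ by Lemma \ref{Lscale}. With Lemma \ref{Lstep} and $(j+1)\eta_j=o(1)$ we get inductively
\begin{equation}\label{irr}
\|Y_i\|\lA u^2,\qquad\|W_{j,6}\|_1\lA ju^2,\qquad\|W_{j,\ge8}\|_1+\|W_{j,\ge6}\|_3+\|W_{j,\ge6}\|_5\lA u^2 .
\end{equation}
Applying (\ref{sup}) to each $Y_i$ at its own scale gives, on $\Omega_j$,
\begin{equation}\label{der4}
\e_j^{|\alpha|}|\partial^\alpha\hat W_{j,4}|\lA u^2+|u|\e_j,\qquad1\le|\alpha|\le4 .
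\end{equation}
The same bounds hold for $W_j^t$.

\smallskip
\emph{Step 2: the quadratic kernel.} For a region $O$ of scale $j$ put $[w]_O=\max_{|\alpha|\le3}\e_j^{|\alpha|-2}\sup_O\|\partial^\alpha w\|$. Let $a_j=[w_j']_{O_j}$, so that $a_0\lesssim|u|$. We estimate the quadratic part of (\ref{wick}) on $\Omega_j$.

The term $m=1$ is $-wC_jw$. The term $m=2$ joins a quartic and a quadratic vertex, and $\int^\sharp\|C_j\|\|B_j\|\lesssim1$. By (\ref{sup}), both have $[\,\cdot\,]_{\Omega_j}\lA|u|\,[w_j^t]_{\Omega_j}$.

The term $m=3$ joins two quartic vertices. We route $\kk$ through the tree line. Since $\int^\sharp\|B_j\|\lesssim\e$, with a bounded density along the curve, Lemma \ref{Lgeo}(ii) gives for $\kk\in\Omega_j$
\begin{equation}\label{sun}
\int^\sharp\!\!\int^\sharp d\pp\,d\pp'\,\|B_j(\pp)\|\,\|B_j(\pp')\|\,\|\partial^\alpha C_j(\kk+\pp+\pp')\|\lesssim j\,\e^{2-|\alpha|}.
\end{equation}
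So this term is $\lA ju^2$.

The term $m=4$ joins a sextic vertex, carrying both external legs, to a quartic one. It has one more loop integral, of size $\e$. By (\ref{sup}) and (\ref{irr}) it is $\lA j|u|^3$. The terms $m\ge5$ are $\lA|u|^3$, by (\ref{gain}) and (\ref{irr}). Gronwall's inequality in $t$ now gives
\begin{equation}\label{dw}
[w_j^t-w_j]_{\Omega_j}\lA|u|\,[w_j]_{\Omega_j}+ju^2 .
\end{equation}

Next consider (\ref{absorb}). Mollification gives $\|\partial^\alpha K_{j+1}\|\lesssim a_j\e_j^{2-|\alpha|}$ for $|\alpha|\le7$. Let $r_{j+1}$ be the quadratic term produced by the change of Wick ordering. We claim that
\begin{equation}\label{rw}
[r_{j+1}]_{\Omega_j}\lA|u|a_j .
\end{equation}
The terms with two or more contractions have sector norm $\lA\eta_j^2|u|$, which suffices. For the single contraction, interpolate linearly between $D_j$ and $D_{j+1}$. We obtain integrals $\int^\sharp f/E^2$ over the support of $\chi_{j+1}$, where $f$ contains $K_{j+1}$ and a quartic vertex. So $|f|+\e|\partial_pf|\lA|u|a_j\e^2$. The radial derivative of $E$ is bounded away from zero. One integration by parts bounds the integral by $|u|a_j\e\int^\sharp|E|^{-1}\lesssim|u|a_j\e^2$. Each derivative in $\kk$ costs $\e^{-1}$, and (\ref{rw}) follows.

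It follows that $[w_{j+1}]_{\Omega_{j+1}}\lesssim a_j$. On $O_{j+1}$ we have $w_{j+1}=w'_j-\phi_{j+1}*w_j'+r_{j+1}$. By Taylor's formula, $[w_j'-\phi_{j+1}*w_j']_{O_{j+1}}\le C_0\gamma^{-1}a_j$. Together with (\ref{dw}) at scale $j+1$, this gives $a_{j+1}\le a_j/2+O_A((j+1)u^2)$ for large $\gamma$. Hence, by (\ref{uJ}),
\begin{equation}\label{aj}
a_j\lA2^{-j}|u|+ju^2\lA|u| .
\end{equation}
This proves the first part of (\ref{H}).

We also need the sector norm of $w_{j+1}$. In position space, $w'_j-\phi_{j+1}*w'_j$ is $w_j'$ times a function bounded by $C_0(\e_{j+1}|\xx|)^4$. So its norm at scale $j+1$ is at most $C_0\gamma^{-3}\|w_j'\|_1$. The function $\phi_{j+1}*w_j'-K_{j+1}$ is smooth on scale $\e_{j+1}$, and the criterion before (\ref{cov}) bounds its norm by a constant times $a_j\e_j^{1/2}$. Finally $\|r_{j+1}\|_1\lA\eta_j|u|$. Therefore
\begin{equation}\label{w1}
\|w_j\|_1\lA u^2+|u|\e_j^{1/2}.
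\end{equation}

\smallskip
\emph{Step 3: the curvature.} The bound (\ref{aj}) is not enough here, because $\sum_ja_j$ is not small. But the curvature of $\FF_j$ at $k$ involves only $D_j$, its gradient, and $\partial_\tau^2D_j$ at $(0,k)$, where $\tau$ is the tangent to $\FF_j$ at $k$. By construction,
\[
D_j-D_0=w_0'-w_j+\sum_{i<j}(w_i'-w_i)+\sum_{i\le j}r_i .
\]
We reconsider $\partial_\tau^2(w_i'-w_i)$. By Step 2, all the terms with $m\ne3$ are $\lA u^2$. For $m=3$, the terms in which a derivative falls on a vertex are $\lA i|u|(u^2+|u|\e_i)$, by (\ref{der4}) and (\ref{sun}).

It remains to consider both derivatives on the tree line. The vector $\tau$ is within $o(\e_i)$ of the tangent to $\FF_i$ near $k$. Let $\vartheta$ be the sine of the angle between $\tau$ and the tangent to $\FF_i$ near the momentum of the line. Then $|\partial_\tau E_i|\lesssim|\vartheta|+l_i$ on the line, and so $\|\partial_\tau^2C_i\|\lesssim\e_i^{-3}(\vartheta^2+\e_i^{1/2})$. By Lemma \ref{Lgeo}(ii), the weight $\vartheta^2$ removes the logarithm in (\ref{sun}).

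Thus $\|\partial_\tau^2(w_i'-w_i)\|\lA u^2$. Using (\ref{rw}), (\ref{aj}) and $J|u|\lA1$, we get $\|\partial_\tau^2(D_j-D_0)\|\lA|u|$. Together with (\ref{dir2}), this shows that the curvature of $\FF_j$ differs from the free one by $o(1)$. So (\ref{H}) is proved.

\smallskip
\emph{Step 4: the quartic kernel.} By Lemma \ref{Lstep}, (\ref{irr}) and (\ref{w1}),
\begin{equation}\label{Y4}
Y_{i,4}=\mathcal B_i+O_A\big(|u|^3+u^2\e_i^{1/4}\big)\qquad\text{in }\|\cdot\|_3 .
\end{equation}
Here $\mathcal B_i$ is $\int_0^1dt\,Q^2$ with both vertices equal to $W_{i,4}$. It is the sum of a particle-particle bubble and two particle-hole bubbles, one for each \emph{channel}, that is, each splitting of the four legs in two pairs. The errors in (\ref{Y4}) add up to $o(u)$.

Fix a small $\theta>0$, after $A$; from now on $o(\cdot)$ may depend on $A$ and $\theta$. Consider a quadruple of sectors compatible with momentum conservation, with centers $p_1,\dots,p_4$. The channel $ab|cd$ is \emph{soft} if $|p_a+p_b|\le\theta^2$ for one of its pairs. The quadruple is \emph{exceptional} if, for some labeling, $ab|cd$ is soft and the sine of the angle between the tangents at $p_a$ and $p_c$ is at most $\theta$. Otherwise it is \emph{regular}.

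Let $l_j\ll\theta^2$. A regular quadruple has at most one soft channel, because two soft channels force all the tangents to be parallel up to $O(\theta^2)$. The momentum $\qq$ transferred in a soft channel is nearly a chord of the curve both at $p_a$ and at $p_c$. Its components along the two normals are therefore $\lesssim\theta^2|q|+\e_j$. For a regular quadruple this gives
\begin{equation}\label{soft}
|\qq|\lesssim\e_j/\theta .
\end{equation}
In the other channels $|q|\ge\theta^2/2$.

Let $\mathsf P=\frac12\left(\begin{smallmatrix}1&1\\1&1\end{smallmatrix}\right)$, and define
\begin{equation}
\lambda_j=u(1-\mathsf P)+\frac{u\,\mathsf P}{1+u\bar\nu j\log\gamma}.
\end{equation}
By (\ref{uJ}), $|u|\le\|\lambda_j\|\le2|u|/\delta$ and $\lambda_{j+1}-\lambda_j=-\bar\nu\log\gamma\ \lambda_j\mathsf P\lambda_j+O(|u|^3)$. For a regular quadruple $\bs$, let $\mathcal L=V_{\lambda_j}$ if its particle-particle channel is soft, and $\mathcal L=V_u$ otherwise. Put
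\[
\Xi_j=\max_{\bs\ \rm regular}\big|(W_{j,4}-\mathcal L)^\bs\big|_{\e_j,4}.
\]
We claim that
\begin{equation}\label{Xi}
\Xi_j\lesssim o(u)+\sum_{i<j}\big[(\|\lambda_i\|+\Xi_i)\,\Xi_i+\theta A^2u^2\big].
\end{equation}

Let $j_1$ be the last scale at which $l_j\ll\theta^2$ or $l_j\ll\kappa\mu$ fails, where $\kappa$ is given by Lemma \ref{Lgeo}(iii). Then $j_1\lesssim|\log\mu|+O_\theta(1)$, so $j_1|u|=o(1)$. The scales $i\le j_1$ therefore contribute $o(u)$ to both $W_{j,4}$ and $\lambda_j$.

Let $j_1<i<j$, and let $\bs$ be regular at scale $j$. A bubble in $\mathcal B_i$ is a sum over pairs of internal sectors. By (\ref{cov}), each pair contributes at most a constant times $N_i^{-1}$ times the norms of the two vertices. The first internal sector determines the second up to $O(1)$ choices. In a channel that is not soft there are only $O(\theta N_i)$ pairs, by Lemma \ref{Lgeo}(iii). So that bubble is $\lesssim\theta A^2u^2$.

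In a soft channel, the quadruples at the two vertices are soft in the same channel. They are regular except for $O(\theta N_i)$ internal pairs. We may thus replace both vertices by $V_{\lambda_i}$ in the particle-particle case, and by $V_u$ in the particle-hole case. The cost is the bracket in (\ref{Xi}).

With local vertices the bubble depends only on $\qq$. The $O(N_i)$ pairs that contribute have total norm $|\cdot|_{\e_i,4}$ of order one. By (\ref{soft}) and (\ref{bump}) we may set $\qq=0$, with an error $O_{A,\theta}(u^2\e_j/\e_i)$, whose sum over $i$ is $o(u)$. Writing $G=D_i^{-1}$, we are left with $-V_{\lambda_i\pi\lambda_i}$ in the particle-particle channel, where
\[
\pi_{\rho\rho'}=\int^\sharp(\chi_i^2-\chi_{i+1}^2)\,G_{\rho\rho'}(\pp)\,G_{\rho\rho'}(-\pp).
\]
In a particle-hole channel we are left with $u^2$ times integrals $\int^\sharp(\chi_i^2-\chi_{i+1}^2)\,G(\pp)\otimes G(\pp)$.

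To evaluate them, replace the Matsubara sum by an integral. Write $G=\operatorname{adj}D_i/E_i$. At fixed polar angle use $E_i\in\mathbb C$ as the integration variable, and freeze the Jacobian and the adjugate at their values on the curve. The cutoffs become radial in $E_i$. The error is $O(\e_i^{1/2}+(\bar\beta\e_i)^{-1})$, which is summable in $i$.

The particle-hole integrand is now radial times $E_i^{-2}$, and its integral vanishes. In the particle-particle case $G(-\pp)=\overline{G(\pp)}$, so the integrand is radial times $|E_i|^{-2}$, with integral $2\pi\log\gamma$. The frozen quantities are $o(1)$-close to the free ones, and the entries of the free band projection have modulus $1/2$. Hence $\pi=\bar\nu\log\gamma\,\mathsf P+o(1)$, up to the summable error. This reproduces the recursion for $\lambda_j$ and proves (\ref{Xi}).

The constant in (\ref{Xi}) depends neither on $A$ nor on $\theta$. As long as $\Xi_i\le|u|$, Gronwall's inequality and (\ref{uJ}) give
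\begin{equation}\label{Xi2}
\Xi_j\le\big(C_\delta\,\theta A^2+o(1)\big)|u| ,
\end{equation}
with $C_\delta$ independent of $A$ and $\theta$. For small $\theta$ this is less than $|u|$, so (\ref{Xi2}) propagates.

\smallskip
\emph{Step 5: the choice of $A$.} In this step $C_\delta$ denotes various constants independent of $A$. By Lemma \ref{Lscale}, $\|W_{j,4}\|_3\lA|u|$ already follows from (\ref{irr}). By Lemma \ref{Lgeo}(i), a given sector belongs to $O(N_j)$ quadruples, of which $O(\theta N_j)$ are exceptional. Taking $\theta$ small compared with this $A$-dependent bound, we get from (\ref{Xi2})
\[
\|W_{j,4}\|_1\le C_\delta|u| .
\]
For $j\le j_1$ the same follows directly from $W_{j,4}=V_u+o(u)$.

The other two marginal norms now obey linear inequalities. In $\mathcal B_i$, orient the lines towards the vertex with two fixed legs. This gives $\|\mathcal B_i\|_3\lesssim\|W_{i,4}\|_1\|W_{i,4}\|_3$, and so
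\[
\|W_{j,4}\|_3\lesssim|u|+C_\delta|u|\sum_{i<j}\|W_{i,4}\|_3 .
\]
In $Y_{i,6}$ the terms with $m\ge3$ are $\lA u^2/N_i$, by (\ref{gain}). The terms containing $w$ are controlled by (\ref{w1}), and the change of ordering by Step 1. All these add up to $o(u)$. The remaining terms have one quartic vertex and one vertex with four or six legs. Hence
\[
\|W_{j,6}\|_1\lesssim o(u)+C_\delta|u|\sum_{i<j}\big(C_\delta|u|+\|W_{i,6}\|_1\big).
\]
By Gronwall's inequality and (\ref{uJ}), both norms are at most $C_\delta|u|$. The rest of $\|W_j\|$ is $o(u)$, by (\ref{irr}), except for $\|w_j\|_1$. For the latter, (\ref{w1}) and (\ref{aj}) hold with the coefficient of $|u|$ independent of $A$, because that term comes from $a_0$. So $\|W_j\|\le C_\delta|u|$, and we take $A$ larger than this constant.
\end{proof}

\subsection{The Schwinger functions}\label{schw}

\emph{Thermodynamic limit and analyticity.} Fix $(U,\mu,\beta)$, and keep all the cutoffs, propagators and subtractions constructed above. We repeat the same finite sequence of operations with three changes.

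First, the loop lines are periodized in a box of side $L$. Second, the initial interaction is changed by small complex variations of $U$ and $\mu$. Third, $\psi$ is replaced by $\psi+\psi^\circ$, with $\psi^\circ$ an external field. The legs of $\psi^\circ$ are never contracted, have no restriction on their momentum, and carry a small weight in the norms. Without momentum conservation the factor in Lemma \ref{Lscale} becomes $(4C_0)^nR^{5-n/2}$. So each change of scale is still a bounded linear map.

Each integration is a series of multilinear maps, dominated as in Lemma \ref{Ltree} on a ball of fixed radius. The unperturbed trajectory has norm $O(U)$ and lies well inside this ball. As $L\to\infty$, the loop lines converge pointwise and their Gram constants converge. By dominated convergence and induction on the steps, all series converge for large $L$, small variations and a small weight. Their sums are analytic in the variations and converge as $L\to\infty$.

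The same holds for the constant terms per unit volume. The change of normalization of the Gaussian integration is a Riemann sum of $\log\det(D\,(D^0)^{-1})$, with finitely many frequencies. This proves (a).

\smallskip
\emph{The two point function.} We must estimate $\VV_2$ in (\ref{SV}). In the original units, the inert terms of Section \ref{dirac} add up to $O(|U|\min\{\omega,1\}^2)$. They vanish unless $\omega\ge8\mu$, and there $\omega\lesssim d$. If $\beta\mu\le\pi\gamma$, the last integration adds $O(|U|\beta^{-2})$, and $\beta^{-1}\lesssim d$. Otherwise we have to bound $w_J'$ at a given momentum $\kk_\star$, which may lie outside $\Omega_J$. We use the rescaled units.

Let $j_\star$ be the last scale such that $\Omega_{j_\star}$ contains the ball of radius $\e_{j_\star+1}$ around $\kk_\star$, with $j_\star=0$ if there is none. Then $\e_{j_\star}\lesssim\min\{d,1\}$, and $\|w'_{j_\star}(\kk_\star)\|\lA|u|\e_{j_\star}^2$ by Step 2 or (\ref{init}).

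For $j>j_\star$ we also follow the kernels with one or two external legs of momentum $\pm\kk_\star$. These legs get a label $\star$, whose sector is the ball of radius $\e_j$, and a weight $N_{j_\star}/N_j$ in the norms. The weight compensates the factor $R$ in Lemma \ref{Lscale}. A quadratic kernel with one $\star$ leg is a restriction of $w_j$, and the one with two $\star$ legs is inert. Let $n_j'$ and $n_j''$ be the norms of the parts with one and two $\star$ legs, without the inert kernel. These legs are never contracted, so the proof of Lemma \ref{Lstep} gives
\[
n_j'\lA|u|+\sum_{i<j}(|u|+\eta_i)\,n_i',\qquad n_j''\lA|u|+\sum_{i<j}\big[(|u|+\eta_i)\,n_i''+n_i'^{\,2}\big].
\]
Hence $n_j',n_j''\lA|u|$.

With the weights, the norm of the inert kernel controls its value at $\kk_\star$ divided by $\e_{j_\star}$. We list the changes of this value at scale $j$. The terms with $m\ge3$ give $u^2\e_{j_\star}/N_j$, by (\ref{gain}). The terms with $m\le2$ give $u^2\e_j\e_{j_\star}$, since $\|w_j^t\|\lA|u|\e_j^2$ on $\Omega_j$. The change of Wick ordering gives $\eta_j|u|\e_{j_\star}$, and $K_j$ gives $|u|\e_j^2$. The sum over $j$ is $\lA|u|\e_{j_\star}^{3/2}$.

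Back in the original units, we have shown that
\[
\|\VV_2(\kk)\|\lA|U|\,d^{3/2}(d+\mu)^{1/2}.
\]
Since $\|D^{-1}\|\lesssim1/d$, (\ref{two}) follows from (\ref{SV}). The bounds on $\Sigma$ and the properties of $\FF$ follow from Lemma \ref{Ldirac}, (\ref{dir2}) and Theorem \ref{flow}.

To get (\ref{qp}), note that every term of $\Sigma$ satisfies $\|\partial^\alpha K\|\lA|U|\,\ell^{2-|\alpha|}$ for $|\alpha|\le2$, where $\ell$ is its scale in the original units. So $\partial\Sigma$ is H\"older continuous with exponent $1/2$ and constant $O(U)$. At $p\in\FF$ the Hermitian matrix $D(0,p)$ has one zero eigenvalue, with projection $P$, and one eigenvalue of size $\asymp\mu$. Put $Z=i\tr(P\partial_{k_0}D)$ and $Zv_F=\tr(P\partial_nD)$. These are real by Lemma \ref{Lsym}(i). Then $\tr PD(\kk)=Z(-ik_0+v_Ft)+O(d^{3/2})$, and by the Schur complement formula
\[
D^{-1}=\frac{P+O(d/\mu)}{\tr PD+O(d^2/\mu)} .
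\]
This proves (b).

\smallskip
\emph{The Cooper vertex.} Amputating with $\hat S$ instead of $D^{-1}$ changes $\VV_4$ by a relative error $O(U)$, by (\ref{two}). If $\beta\mu\le\pi\gamma$, then $\VV_4=V_U+O(U^2)$ and $\Pi=O(1)$, so (c) holds.

Otherwise the four momenta lie in $\Omega_J$, where $\VV_4=W_{J,4}+O(u^2)$. Theorem \ref{flow} and (\ref{sup}) give $|\Gamma|\le C|U|$. If $J\le j_1$, then $W_{J,4}=V_u+o(u)$ and $U\Pi=o(1)$, which gives (\ref{cooper}). If $J>j_1$, take $\theta$ small compared with the angle between the tangents. The quadruples containing the four momenta are then regular, with a soft particle-particle channel. By (\ref{Xi2}), in the original units,
\[
\Gamma=\frac U{1+U\nu J\log\gamma}+\big(O(\theta A^2)+o(1)\big)\,U .
\]
Since $\nu J\log\gamma=\Pi+O(1)$ and $\theta$ is arbitrary, (\ref{cooper}) follows. The proof of Theorem \ref{main} is complete.\qed

\appendix
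\section{The non-interacting theory}\label{appA}

Use the linear coordinates $a=k(\delta_2-\delta_3)$, $b=k(\delta_3-\delta_1)$, $c=k(\delta_1-\delta_2)$, modulo $2\pi$. Then $|v|^2=3+2(\cos a+\cos b+\cos c)$. The Fermi curves are the level sets
\[
8\cos\tfrac a2\cos\tfrac b2\cos\tfrac c2=|1-\mu^2|,\qquad a,b,c\in(-\pi,\pi).
\]
Here $a+b+c=0$ if $1<\mu<3$. If $0<\mu<1$, then $a+b+c=\pm2\pi$, which gives the two curves $\mathcal C_\pm$; on $\mathcal C_+$ one has $a,b,c\in(0,\pi)$. The function $\Phi=-\log(\cos\frac a2\cos\frac b2\cos\frac c2)$ has a positive definite Hessian. So all the curves have positive curvature.

In polar coordinates $(r,\varphi)$ around $p_F^+$, with a suitable origin of angles,
\begin{equation}\label{warp0}
|v|^2=\tfrac94r^2+\tfrac98r^3\cos3\varphi+O(r^4).
\end{equation}
Hence, after division by $\mu$, the curves tend smoothly to circles as $\mu\to0$. Since the Brillouin zone has area $8\pi^2/(3\sqrt3)$, we also get $\nu(E)=E/(\sqrt3\pi)+O(E^2)$. The function $\nu$ is integrable on $(0,3)$, and it is smooth and positive on $(0,1)\cup(1,3)$. Write $\Pi$ as an integral against $\nu(E)\,dE$, and replace $\nu(E)$ by $\nu(\mu)$ for $|E-\mu|\le c\mu$. This gives (\ref{Pi}).

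\begin{lemma}\label{Lfree}
Let $0<\mu<1$.

(i) $\mathcal C_-$ is not a translate of $\mathcal C_+$.

(ii) If $k,k^*\in\mathcal C_+$ have opposite outward normals, then $2k+k^*\notin\mathcal C_+\cup\mathcal C_-$.
\end{lemma}

\begin{proof}
(i) Otherwise $\mathcal C_+$ would be centrally symmetric. By rotation invariance its center would be $(\frac{2\pi}3,\frac{2\pi}3,\frac{2\pi}3)$. On the line $b=c=\frac{2\pi}3+t$ one has $|v|=|1+2\cos b|$. Equal values at $\pm t$, with $0<t<\pi/3$, would force $\cos t=1$.

(ii) The coordinates of $2k+k^*$ lie in $(0,3\pi)$ and add up to $6\pi$. For a point of $\mathcal C_-$ they would all lie in $(\pi,2\pi)$, which is impossible. For a point $p\in\mathcal C_+$ we would have, up to a permutation, $2k+k^*=p+(0,2\pi,2\pi)$. Then $k=(a,b,c)$ has $a<\pi/2$, and $p-k^*=2(k-\mathsf M)$ with $\mathsf M=(0,\pi,\pi)$. Since $\pi-b$ and $\pi-c$ are smaller than $a$,
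\[
2\nabla\Phi(k)\cdot(\mathsf M-k)=-a\tan\tfrac a2+(\pi-b)\tan\tfrac b2+(\pi-c)\tan\tfrac c2>-\tfrac\pi2+\tfrac\pi2+\tfrac\pi2>0 .
\]
So $\nabla\Phi(k)\cdot(p-k^*)<0$. But $k^*$ minimizes $p\mapsto\nabla\Phi(k)\cdot p$ on $\mathcal C_+$, a contradiction.
\end{proof}

\section{Geometry of the Fermi curves}\label{appB}

We use the rescaled units. Let $\FF$ be one of the sets $\FF_j$, equipped with arc length, and assume (\ref{H}) up to scale $j$.

\begin{lemma}\label{Lgeo}
For $U$ small enough the following hold.

(i) A given sector belongs to $O(N)$ quadruples compatible with momentum conservation. If $l\ll\theta^2$, then $O(\theta N)$ of them are exceptional.

(ii) Let $p_0\in\FF$ and $0<r<1/2$. The set of $(p_1,p_2,p_3)\in\FF^3$ with $|p_0+p_1+p_2+p_3|\le r$ has measure $\lesssim r^2\log(1/r)$. Let $\vartheta$ be the largest sine of the angles between the tangent at $p_0$ and those at the other points. Then the integral of $\vartheta^2$ over this set is $\lesssim r^2$.

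(iii) For each $\theta>0$ there is $\kappa>0$ such that, if $U$ is small depending on $\theta$ and $|q|\ge\theta^2/2$, the set $\{p\in\FF:\dist(p+q,\FF)\le\kappa\mu\}$ has length at most $\theta$.
\end{lemma}

Distances are those of the torus. To obtain (\ref{sun}) from (ii), take $p_0$ nearest to $k$ and $r\asymp\e$. The condition that the third momentum lies within $O(\e)$ of $\FF$ is dominated by $\e^{-1}$ times an integral over $p_3$.

\begin{proof}
\emph{Parts (i) and (ii).} Parametrize the curves by polar angles, and include the limit $\mu=0$. In this limit the curves are two circles, and momentum conservation requires two of the four points on each. The parameters form a compact set, and $\FF$ is $C^1$-close to the free Fermi set. It therefore suffices to work near each solution of $p_0+p_1+p_2+p_3=0$ for the free curves. Every solution is of one of three types:
\begin{itemize}
\item[(R)] the tangents at $p_1,p_2,p_3$ are not all parallel;
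\item[(D)] the outward normals at $p_1,p_2,p_3$ coincide;
\item[(S)] the tangents are parallel and, after relabeling, $p_3=-p_1$ and $p_2=-p_0$.
\end{itemize}
Indeed, suppose that neither (R) nor (D) holds. We may assume that $p_1,p_2$ have the same normal and $p_3$ the opposite one. If $p_3$ lies on the reflection of the curve of $p_1$ or of $p_2$, strict convexity gives (S). Otherwise $\mu<1$ and the three points lie on the same curve, with $p_1=p_2$. This is excluded by Lemma \ref{Lfree}(ii) for $\mu>0$, and by momentum conservation for $\mu=0$.

In case (R) the map $(p_1,p_2,p_3)\mapsto p_1+p_2+p_3$ is a submersion, so the measure in (ii) is $\lesssim r^2$. In case (D), write the three arcs as graphs of functions $f_a$ over their common tangent, with $f_a''\asymp1$. For fixed $x_1+x_2+x_3$, the function $\sum_af_a(x_a)$ is uniformly convex in $(x_1,x_2)$. Integrating in polar coordinates around its minimum, the set where it lies in an interval of length $2r$ has area $\lesssim r$. The measure is again $\lesssim r^2$. In both cases, taking $r\asymp l$ shows that there are $\lesssim l^2/l^3=N$ triples of sectors.

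In case (S) use graphs $f,\tilde f$ over the common tangent, with $|f''|,|\tilde f''|\asymp1$. Write
\begin{gather*}
p_1=(x,f(x)),\qquad-p_3=(x-w,f(x-w)),\\
-p_0=(\tilde x,\tilde f(\tilde x)),\qquad p_2=(\tilde x-\tilde w,\tilde f(\tilde x-\tilde w)).
\end{gather*}
Conservation of momentum up to $r$ implies
\begin{equation}\label{hyp}
|w-\tilde w|\lesssim r,\qquad|wy|\lesssim r,\qquad y:=\int_0^1\big[f'(x-tw)-\tilde f'(\tilde x-tw)\big]\,dt .
\end{equation}
For fixed $\tilde x$ the map $(x,w)\mapsto(y,w)$ is bi-Lipschitz, and $\vartheta\lesssim|w|+|y|+r$. Integration over the region (\ref{hyp}) gives both bounds in (ii).

Momenta in sectors are within $O(\e)$ of the curve, so they satisfy (\ref{hyp}) with $r\asymp l^2$. Thus $|w|\lesssim l$ or $|y|\lesssim l$. Moving $\tilde x$ inside its sector changes $y$ by $O(l)$. This cross is covered by $O(N)$ squares of side $l$, each of which determines the sectors up to $O(1)$ choices. An exceptional quadruple admits the same parametrization, with $|w|,|y|\lesssim\theta$. This proves (i).

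\emph{Part (iii).} Suppose that it fails along a sequence with $U,\kappa\to0$, and pass to a subsequence on which $\mu$ converges. If the limit is positive, a translate of the free Fermi set by some $q\ne0$ meets that set in positive length. The curves are real analytic, so one component is a translate of a component by $q$. This is impossible for the same component, and Lemma \ref{Lfree}(i) excludes the other.

If $\mu\to0$, the limiting curves are two circles. An overlap of positive length is possible only if $q=q_*+q'$, where $q_*$ takes one Dirac point to the other and $q'\to0$. We then need the first correction to the circles.

In the original units, and within $O(\mu)$ of $p_F^+$, the third derivatives of $\det D_{[h^*]}-\det D^0$ are $O(U)$. This follows from (\ref{dir2}), since $D^0=O(\mu)$ there. By Lemma \ref{Lsym}(ii), the second order Taylor polynomial of this difference at $p_F^+$ is rotation invariant. In the rescaled units, $E_j-E_0=O(\mu U)$ by (\ref{H}). With (\ref{warp0}), the rescaled curve around $p_F^+$ is
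\[
r(\varphi)=r_0+c_1\mu\cos3\varphi+o(\mu),\qquad r_0\to\tfrac23,\qquad|c_1|\asymp1 .
\]
The other curve has radius $r(\varphi+\pi)$. At the overlapping points, therefore,
\[
2c_1\mu\cos3\varphi\pm q'\cdot(\cos\varphi,\sin\varphi)=o(\mu+|q'|).
\]
Divide by $\mu+|q'|$ and pass to the limit. A nonzero trigonometric polynomial would vanish on a set of positive measure, which is impossible.
\end{proof}

\end{document}
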